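\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\Im}{\mathrm{Im}\,}

\begin{document}

\title{Cremer frequencies carry no KAM circles:\\ the standard map at every parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Cremer exhibited explicit irrational numbers which never occur as rotation numbers of Siegel disks of nonlinear rational maps. We prove a counterpart for the standard map
\[
x_{n+1}-2x_n+x_{n-1}=k\sin x_n .
\]
Suppose $q^{-2}\log\log(1/\|q\omega\|)$ is unbounded above. Then there is no $k\neq0$ for which the map possesses a real analytic invariant circle of rotation number $\omega$, or an invariant circle with H\"older conjugacy to the rotation by $\omega$. Moreover the Aubry--Mather measure is carried by a set of Hausdorff dimension zero.

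\smallskip\noindent
Abstractly, we work with Frenkel--Kontorova lattices in any dimension and with any non-constant trigonometric polynomial as potential. We show that the Peierls--Nabarro barrier of every periodic problem with $N$ sites is at least $\exp(-\exp(CN^2))$. No smallness or genericity is assumed. The proof continues constrained equilibria into the complex upper half plane, where their imaginary parts obey a maximum principle. Our arithmetic condition is much more restrictive than failure of the Brjuno condition, and we do not exclude non-analytic invariant circles with singular dynamics.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{A question of Cremer type}

The first explicit obstruction to linearization in complex dynamics is due to Cremer \cite{Cre}. If $\omega$ is approximated by rationals at a sufficiently fast double exponential rate, then no rational map of degree at least two is linearizable at a fixed point with multiplier $\exp(2\pi\mi\omega)$. The strength of this statement lies in its quantifiers. The number $\omega$ is written down first, and the conclusion holds for every map of the class.

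For area-preserving twist maps, the negative results are of a different kind. Either a perturbation is designed to destroy a circle of given frequency, or a power series in the perturbation parameter is shown to diverge. Neither approach decides whether the standard map at $k=1/2$, say, possesses an analytic invariant circle of a given Liouville frequency. To our knowledge, no explicit irrational number was known to be forbidden for all $k\neq0$. See section \ref{Earlier} for the literature.

We supply such numbers, and so confirm the following principle:
\begin{center}
\emph{Frequencies too close to resonance are not KAM frequencies, at any parameter.}
\end{center}

\subsection{Lattice setting}\label{Setting}

Fix a dimension $d\geq1$ and a non-constant real trigonometric polynomial $V$ of period $2\pi$ and degree $m$. Put $f:=V'$ and
\begin{equation}\label{Lambda}
\Lambda:=2d+\max_{|\Im x|\leq1}|f'(x)| .
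\end{equation}
The letter $C$ denotes positive constants which depend on $V$ and $d$ only, and which may change from line to line.

Let $q\geq3$ and $p\in\{0,\ldots,q\}^d$; no coprimality is required. A \emph{configuration} is a real or complex family $x=(x_n)_{n\in\Z^d}$ with
\[
x_{n+qe_j}=x_n+2\pi p_j,\qquad j=1,\ldots,d .
\]
It is determined by its values at the $N:=q^d$ sites $n\in\{0,\ldots,q-1\}^d$, which we view as a discrete torus. All sums and quantifiers over $n$ refer to these sites. The Frenkel--Kontorova energy and the forces are
\begin{align}
W(x)&:=\sum_n\Big(\tfrac12\sum_{j=1}^d(x_{n+e_j}-x_n)^2+V(x_n)\Big),\\
E_n(x)&:=-\partial W/\partial x_n=\sum_{|l-n|=1}(x_l-x_n)-f(x_n).\label{En}
\end{align}
We call $x$ a \emph{clamped equilibrium} if
\begin{equation}\label{clamped}
E_n(x)=0\qquad\text{for all }n\neq0 .
\end{equation}
The remaining force $G:=E_0$ acts on the clamp at site $0$. A clamped equilibrium is \emph{stable} if it is real and the Hessian $J$ of $W$ with respect to $(x_n)_{n\neq0}$ is positive semidefinite. Our main object is the set of clamp positions which can be held with little force,
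\begin{equation}\label{S}
S(\eps):=\{x_0 \bmod 2\pi\mid x\text{ is a stable clamped equilibrium},\ |G(x)|\leq\eps\}.
\end{equation}
The \emph{Peierls--Nabarro barrier} is the $2\pi$-periodic function
\begin{equation}\label{B}
B(\xi):=\min_{x_0=\xi}W(x)-\min W ,
\end{equation}
with minima taken over real configurations.

\subsection{Abstract result}

\begin{thm}\label{thmmain}
For all $p,q$ as above and all $0<\eps\leq\frac12$, the set $S(\eps)$ is a union of at most $\exp(CN^2)$ arcs or points. Its Lebesgue measure satisfies
\begin{equation}\label{measure}
|S(\eps)|\leq\frac{\exp(CN^2)}{\sqrt{\log(1/\eps)}} .
\end{equation}
\end{thm}

\begin{cor}\label{corB}
For all $p,q$ as above,
\begin{equation}\label{Blower}
\max B\geq\exp\big(-\exp(CN^2)\big).
\end{equation}
\end{cor}

In particular, periodic ground states never form a continuous sliding family. This holds for every rational slope, every dimension, and every nonzero amplitude of the potential.

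\subsection{Ground states at Cremer frequencies}

A \emph{hull function} is a nondecreasing function $U:\R\to\R$ with $U(\theta+2\pi)=U(\theta)+2\pi$. It describes the configurations $x_n=U(\theta+2\pi n\cdot\omega)$ of frequency $\omega\in\R^d$. We call $U$ a \emph{ground state} of frequency $\omega$ if it minimizes Percival's functional
\begin{equation}\label{Percival}
\mathcal P_\omega(U):=\frac1{2\pi}\int_0^{2\pi}\Big(\tfrac12\sum_{j=1}^d\big(U(\theta+2\pi\omega_j)-U(\theta)\big)^2+V(U(\theta))\Big)\,d\theta
\end{equation}
among all hull functions. Ground states exist for every $\omega$; see \cite{Mat82,ALD,MF,KLR} for background. The \emph{Aubry--Mather measure} $\nu$ on $\R/2\pi\Z$ is the image of $d\theta/2\pi$ under $U$.

Let $\|\cdot\|$ denote the distance to $\Z^d$ in the maximum norm. We call $\omega$ a \emph{Cremer frequency} if
\begin{equation}\label{Cremer}
\limsup_{q\to\infty}\ q^{-2d}\,\log\log\frac1{\|q\omega\|}=\infty .
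\end{equation}
Rational vectors are included. For $d=1$, an irrational example is
\begin{equation}\label{example}
\omega=\sum_{j\geq1}\frac1{q_j},\qquad q_1=4,\qquad q_{j+1}=2^{2^{q_j^3}} .
\end{equation}
Note that \eqref{Cremer} does not involve $V$.

\begin{thm}\label{thmCremer}
Let $U$ be any ground state at a Cremer frequency $\omega$. Then
\begin{enumerate}
\item[(i)] the measure $\nu$ is carried by a set of Hausdorff dimension zero;
\item[(ii)] $U$ is not H\"older continuous, for any positive exponent.
\end{enumerate}
\end{thm}

\subsection{The standard map}

For $d=1$, the equilibria of the infinite chain are the orbits of the twist map
\begin{equation}\label{T}
T(x,r):=\big(x+r+f(x),\ r+f(x)\big)
\end{equation}
on the cylinder $(\R/2\pi\Z)\times\R$. The standard map is the case $f(x)=k\sin x$. By an \emph{invariant circle} we mean a homotopically nontrivial simple closed curve $\Gamma$ with $T(\Gamma)=\Gamma$. By Birkhoff's theorem, $\Gamma$ is a Lipschitz graph over $x$, and $T$ acts on it by an orientation preserving circle homeomorphism \cite{Her,MF}. Let $g:\R\to\R$ be the lift given by \eqref{T}. A \emph{linearization} of $\Gamma$ is a homeomorphic hull function $U$ with
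\begin{equation}\label{lin}
g(U(\theta))=U(\theta+2\pi\omega),
\end{equation}
where $\omega$ is the rotation number.

\begin{thm}\label{thmcircle}
Let $d=1$ and let $\omega$ be a Cremer frequency. Then $T$ possesses
\begin{enumerate}
\item[(i)] no invariant circle of rotation number $\omega$ with a linearization $U$ such that $U$ or $U^{-1}$ is H\"older continuous;
\item[(ii)] no real analytic invariant circle of rotation number $\omega$.
\end{enumerate}
In particular, this applies to the number \eqref{example} and to the standard map at every $k\neq0$.
\end{thm}

In (ii) we only assume that the circle is a real analytic submanifold. Nothing is assumed about the dynamics on it.

\subsection{Outline}

Section \ref{Forces} proves theorem \ref{thmmain}. In section \ref{Ground} we pass from forces to barriers, and from rational to irrational frequencies. This gives corollary \ref{corB} and theorem \ref{thmCremer}. Section \ref{Circles} proves theorem \ref{thmcircle}. Section \ref{Dis} discusses earlier work, the origin of our tools, and what remains open.

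\section{Small forces contradict complex positivity}\label{Forces}

We first describe the mechanism in the extreme case of a continuum of stable equilibria with $G\equiv0$. Continue that curve to $\Im x_0>0$. A maximum principle keeps all $\Im x_n$ positive. The equation $G=0$ then forces $\Im(2d\,x_0+f(x_0))>0$, which fails on an open part of the upper half plane. On the other hand the curve has no boundary above the real axis, and should therefore reach that part. To quantify this conflict, we cut the curve off where $G$ ceases to be small. A bound on the number of solutions of $G=a$ makes the cutoff cheap.

Throughout we write $x_n=u_n+\mi y_n$ and
\begin{equation}\label{sum}
s:=\sum_nx_n=u+\mi h .
\end{equation}

\subsection{Counting solutions}

Any complex clamped equilibrium with $|y_n|\leq H$ for all $n$ satisfies
\begin{equation}\label{apriori}
|x_n-x_0|\leq CN^3e^{mH}.
\end{equation}
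Indeed, $w_n:=x_n-x_0-2\pi n\cdot p/q$ is periodic, vanishes at $n=0$, and has discrete Laplacian $f(x_n)$ at all $n\neq0$. By the Cauchy--Schwarz inequality along paths to $0$, the lowest Dirichlet eigenvalue is at least $N^{-2}$. This proves \eqref{apriori}.

We use Khovanskii's theorem in the following form \cite{Kho}, \cite[Corollary 3.3]{GV}. Let $g_1,\ldots,g_r$ be analytic functions of $t\in\R^\ell$. Assume that each first partial derivative of $g_j$ is a polynomial of degree at most $\alpha$ in $t,g_1,\ldots,g_j$. Consider finitely many real polynomials of degree at most $\beta$ in $t,g_1,\ldots,g_r$, where $\alpha,\beta\geq1$. Then their common zero set in $\R^\ell$ has at most
\begin{equation}\label{Kho}
2^{r^2+1}\big(2\ell(\alpha+\beta)\big)^{\ell+r}
\end{equation}
connected components. The bound does not depend on the coefficients.

\begin{lem}\label{count}
Fix $C_0>0$, and allow $C$ to depend on $C_0$.
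\begin{enumerate}
\item[(i)] Let $\Phi$ be one of the functions $G,x_0,s$, and let $a\in\C$. Then \eqref{clamped} together with $\Phi=a$ has at most $\exp(CN^2)$ isolated solutions in $\C^N$ with $\max|x_n|\leq\exp(C_0N)$.
\item[(ii)] $S(\eps)$ is a union of at most $\exp(CN^2)$ arcs or points.
\end{enumerate}
\end{lem}

\begin{proof}
Use the charts $u_n=\pi k_n+2\arctan t_n$, with $k_n\in\Z$ and $t_n\in\R$. At most $\exp(CN^2)$ of them cover the region in (i). The $4N$ functions
\[
(1+t_n^2)^{-1},\quad\arctan t_n,\quad e^{y_n},\quad e^{-y_n}
\]
satisfy Khovanskii's assumption with $\alpha=3$. In each chart, the real and imaginary parts of our equations are polynomials of degree at most $C$ in these functions and in $t_n,y_n$. Isolated solutions are connected components. Hence \eqref{Kho} proves (i).

For (ii) take $y_n=0$. By \eqref{apriori}, at most $\exp(CN^2)$ charts cover the real clamped equilibria with $0\leq x_0<2\pi$. The symmetric matrix $J$ is positive semidefinite if and only if the non-leading coefficients $D_1,\ldots,D_{N-1}$ of $\lambda\mapsto\det(\lambda+J)$ are nonnegative. With new real variables $\tau_j$, append to \eqref{clamped} the equations
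\[
D_j=\tau_j^2\quad(1\leq j<N),\qquad G^2+\tau_0^2=\eps^2 .
\]
Their degrees are at most $CN$. By \eqref{Kho} there are at most $\exp(CN^2)$ components in each chart. Their $x_0$-projections are connected and have union $S(\eps)$.
\end{proof}

\subsection{The positive part of the complex curve}

\begin{lem}\label{stable}
At a stable clamped equilibrium, the differentials $dE_n$, $n\neq0$, are linearly independent. Thus \eqref{clamped} defines a smooth curve there. If $\det J\neq0$, then $x_0$ is a local coordinate on the curve and $\partial x_n/\partial x_0>0$ for all $n$. If $\det J=0$, then the point is a critical point of $x_0$ on the curve.
\end{lem}

\begin{proof}
The linearization of \eqref{clamped} reads $J\xi'=\xi_0\mathbf b$. Here $\xi'=(\xi_n)_{n\neq0}$, and $\mathbf b$ is the indicator vector of the neighbors of $0$. The off-diagonal entries of $J$ are nonpositive, and $J$ is irreducible because the torus remains connected after removal of one site. We apply the Perron--Frobenius theorem. If $J$ is definite, all entries of $J^{-1}$ are positive. If $J$ is singular, its kernel is spanned by a positive vector. Then $\mathbf b$ complements the range of $J$, and $J\xi'=\xi_0\mathbf b$ forces $\xi_0=0$.
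\end{proof}

Equations \eqref{clamped} define an analytic subset of $\C^N/2\pi\Z(1,\ldots,1)$. Let $\mathcal R$ be the normalization of the union of its one-dimensional irreducible components. This is a possibly disconnected Riemann surface, which maps properly to the ambient space. By lemma \ref{stable} it contains all stable clamped equilibria. The functions $G$, $y_n$, $x_n-x_0$, $e^{\mi x_0}$ and the forms $dx_n$ are single-valued on $\mathcal R$. Define
\begin{equation}\label{Omega}
\Omega:=\{x\in\mathcal R\mid y_n>0\text{ for all }n\},\qquad \eta:=N^{-1}\Lambda^{-N}.
\end{equation}

\begin{lem}\label{positive}
The following statements hold.
\begin{enumerate}
\item[(i)] On $\partial\Omega$ we have $y_0=0$.
\item[(ii)] On $\partial\Omega\cap\{|G|\leq\eta\}$ we have $h\leq1$.
\item[(iii)] There are $b\in\C$ with $|b|<1$, and $c>0$, which depend on $V,d$ only, such that $|e^{\mi x_0}-b|\geq c$ on $\overline\Omega\cap\{|G|\leq1\}$.
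\end{enumerate}
\end{lem}

\begin{proof}
On $\overline\Omega$ all $y_n$ are nonnegative, and \eqref{En} gives
\begin{equation}\label{imag}
\sum_{|l-n|=1}y_l=2d\,y_n+\Im f(x_n)+\Im E_n .
\end{equation}
At a boundary point some $y_n$ vanishes. If $n\neq0$, then $y_l=0$ at all neighbors of $n$, by \eqref{imag}. Following a path to $0$ proves (i).

In case (ii), equation \eqref{imag} at $n=0$ gives $y_l\leq\eta$ at the neighbors of $0$. At any $n\neq0$ with $y_n\leq1$, it gives $y_l\leq\Lambda y_n$ at the neighbors of $n$; see \eqref{Lambda}. Induction along shortest paths yields $y_n\leq\Lambda^N\eta=1/N$ for all $n$. This proves (ii).

For large $\Im x$, the term $e^{-\mi mx}$ dominates $f(x)$. Hence there is $x_*$ with $\Im x_*>0$ and $\Im(2d\,x_*+f(x_*))<-2$. On $\overline\Omega\cap\{|G|\leq1\}$, however, \eqref{imag} at $n=0$ gives $\Im(2d\,x_0+f(x_0))\geq-1$. Therefore $x_0$ avoids a fixed neighborhood of $x_*+2\pi\Z$. This proves (iii), with $b:=e^{\mi x_*}$.
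\end{proof}

By (i), $\Omega$ is a union of connected components of $\{y_0>0\}$. Near any boundary point it is a finite union of sectors, in a suitable holomorphic coordinate. Stokes' theorem therefore applies on $\Omega$ to Lipschitz forms with compact support in $\overline\Omega$. The boundary orientation satisfies $du_0\geq0$.

With $z:=e^{\mi x_0}$, define the locally holomorphic function
\begin{equation}\label{psi}
\psi+\mi\varphi:=-\mi\log\frac{z-b}{1-\bar bz}
\end{equation}
near $\overline\Omega\cap\{|G|\leq1\}$. The real function $\varphi$ and the closed real form $d\psi$ are single-valued. By (iii) and $|z|\leq1$, there are constants $K,\kappa>0$, depending on $V,d$ only, such that on this set
\begin{equation}\label{phibounds}
0\leq\varphi\leq K,\qquad|d\psi|\leq C|dx_0|,\qquad\text{and}\quad d\psi\geq\kappa\,du_0\ \text{ along }\partial\Omega .
\end{equation}
For the last inequality, note that $d\psi=(1-|b|^2)|z-b|^{-2}du_0$ along $|z|=1$.

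\subsection{Proof of theorem \ref{thmmain}}

The number of arcs is bounded by lemma \ref{count}(ii). For $\eps>\eta^2$ we have $\log(1/\eps)\leq CN$, and \eqref{measure} is trivial. We therefore assume $\eps\leq\eta^2$.

\medskip\noindent
\textbf{Step 1:} \emph{cutoffs.}

Fix smooth nonincreasing functions $\rho_0,\sigma_0:[0,\infty)\to[0,1]$ as follows. Let $\rho_0=1$ on $[0,\frac12]$ and $\rho_0=0$ on $[\frac34,\infty)$. Let $\sigma_0=1$ on $[0,\frac14]$, $\sigma_0=0$ on $[1,\infty)$, and $\sigma_0'<0$ on $[\frac12,\frac34]$. Then $|\rho_0''|\leq c_0|\sigma_0'|$ for an absolute constant $c_0$. Put
\begin{equation}\label{H}
H:=(8+2c_0K/\kappa)N,\qquad\rho:=\rho_0(h/H),\qquad\sigma:=\sigma_0(h/H).
\end{equation}
With primes now denoting derivatives with respect to $h$,
\begin{equation}\label{rhosigma}
|\rho''|\leq\frac{c_0}H\,|\sigma'| .
\end{equation}
Let $\chi$ be the function on $\mathcal R$ which equals $1$ for $|G|\leq\eps$, vanishes for $|G|\geq\eta$, and is affine in $\log|G|$ in between. By lemma \ref{positive}(ii),
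\begin{equation}\label{nearboundary}
\rho=\sigma=1\qquad\text{near }\partial\Omega\cap\operatorname{supp}\chi .
\end{equation}

All integrands below are supported in $\mathcal K:=\overline\Omega\cap\{h\leq H\}$. Normalize $0\leq u_0<2\pi$. Then \eqref{apriori} shows $|x_n|\leq\exp(CN)$ on $\mathcal K$. In particular, $\mathcal K$ is compact.

Let $\Phi$ be $G$, $x_0$, or $s$. Discard the countably many values which $\Phi$ takes at points of $\mathcal R$ where the analytic set \eqref{clamped} is singular, or on components of $\mathcal R$ where $\Phi$ is constant. Any other value is taken at most $M:=\exp(CN^2)$ times on $\mathcal K$, by lemma \ref{count}(i). The area formula bounds the conformally invariant $L^2$-norms of 1-forms on $\mathcal K$:
\begin{equation}\label{norms}
\|dx_0\|_2^2+\|ds\|_2^2\leq Me^{CN},\qquad
\|d\chi\|_2^2\leq\frac{2\pi M}{\log(\eta/\eps)}\leq\frac{4\pi M}{\log(1/\eps)} .
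\end{equation}
We write $\mathcal E$ for any quantity of modulus at most $\exp(CN^2)/\sqrt{\log(1/\eps)}$. By \eqref{norms} and the Cauchy--Schwarz inequality,
\begin{equation}\label{error}
\int_{\mathcal K}d\chi\wedge\gamma=\mathcal E
\qquad\text{if }\ |\gamma|\leq e^{CN}(|dx_0|+|ds|)\ \text{ on }\mathcal K\cap\operatorname{supp}\chi .
\end{equation}

\medskip\noindent
\textbf{Step 2:} \emph{the boundary flux.}

Define
\begin{equation}\label{A}
A:=\int_{\partial\Omega}\chi\,du_0 .
\end{equation}
We claim $A\geq|S(\eps)|$. By lemma \ref{stable} and Sard's theorem, almost every $\xi\in S(\eps)$ comes from a stable clamped equilibrium with $\det J\neq0$. There all $\partial x_n/\partial x_0$ are positive, so that the equilibrium lies on $\partial\Omega$. Moreover $\chi=1$ at that point. Since $\chi\,du_0\geq0$ along all of $\partial\Omega$, the claim follows. It remains to show $A=\mathcal E$.

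\medskip\noindent
\textbf{Step 3:} \emph{the flux at height $h\sim H$.}

The function $v:=u-Nu_0$ is single-valued, and $|v|\leq\exp(CN)$ on $\mathcal K$. By \eqref{nearboundary}, the form $\chi v\,d\sigma$ vanishes on $\partial\Omega$. Stokes' theorem and \eqref{error} give
\[
\int_\Omega\chi\,d\sigma\wedge dv=\int_\Omega v\,d\chi\wedge d\sigma=\mathcal E .
\]
Next we apply Stokes' theorem to $N\chi\sigma\,du_0$, and use $N\,du_0=du-dv$:
\[
NA=N\int_\Omega\sigma\,d\chi\wedge du_0+\int_\Omega\chi\,d\sigma\wedge du-\int_\Omega\chi\,d\sigma\wedge dv .
\]
The first and last terms are $\mathcal E$. Since $\sigma'\leq0$, we obtain
\begin{equation}\label{flux}
\int_\Omega\chi\,|\sigma'|\,du\wedge dh=NA+\mathcal E .
\end{equation}
Note $du\wedge dh\geq0$, because $s=u+\mi h$ is holomorphic.

\medskip\noindent
\textbf{Step 4:} \emph{the omitted disk.}

By \eqref{phibounds} and Stokes' theorem for $\chi\rho\,d\psi$,
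\begin{equation}\label{kappaA}
\kappa A\leq\int_{\partial\Omega}\chi\,d\psi=\int_\Omega\chi\rho'\,dh\wedge d\psi+\mathcal E .
\end{equation}
The wedge product of two holomorphic 1-forms on a Riemann surface vanishes. The imaginary part of $ds\wedge d(\psi+\mi\varphi)=0$ reads $dh\wedge d\psi=d\varphi\wedge du$. The form $\chi\varphi\rho'\,du$ vanishes on $\partial\Omega$, so a last application of Stokes' theorem yields
\[
\int_\Omega\chi\rho'\,d\varphi\wedge du=\int_\Omega\chi\varphi\rho''\,du\wedge dh-\int_\Omega\varphi\rho'\,d\chi\wedge du .
\]
The last term is $\mathcal E$. We insert this into \eqref{kappaA}, and use $0\leq\varphi\leq K$ together with \eqref{rhosigma}, \eqref{flux}, and \eqref{H}:
\[
\kappa A\leq\frac{c_0K}H\,NA+\mathcal E\leq\frac\kappa2A+\mathcal E .
\]
Hence $A=\mathcal E$. By step 2, this proves \eqref{measure} and the theorem. \qed

\section{The lattice: barriers and ground states}\label{Ground}

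\noindent\textbf{Proof of corollary \ref{corB}.}
Let $x$ minimize $W$ under the constraint $x_0=\xi$. Then $x$ is a stable clamped equilibrium. Move $x_0$ by $t\in\R$ and keep the other sites fixed. Since $\partial^2W/\partial x_0^2\leq\Lambda$, we get
\begin{equation}\label{Taylor}
0\leq B(\xi+t)\leq B(\xi)-G(x)\,t+\tfrac12\Lambda t^2 .
\end{equation}
The choice $t=G(x)/\Lambda$ shows $G(x)^2\leq2\Lambda B(\xi)$. Therefore
\begin{equation}\label{BS}
\{B\leq\beta\}\subseteq S\big(\sqrt{2\Lambda\beta}\big)\qquad\text{for all }\beta>0 .
\end{equation}
For any positive $\beta\geq\max B$, the set on the right is the whole circle. Theorem \ref{thmmain} then forces $\beta\geq\exp(-\exp(CN^2))$. \qed

\medskip
We record one more consequence of \eqref{Taylor}. The choices $t=\pm2\pi$ show $|G(x)|\leq\pi\Lambda$. Hence $B$ is Lipschitz, with a constant independent of $p,q$.

Integer shifts of $\omega$ only add a constant to $\mathcal P_\omega$. We may therefore assume $\omega\in[0,1)^d$.

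\begin{lem}\label{mean}
Let $U$ be a ground state of frequency $\omega$, with Aubry--Mather measure $\nu$. For $q\geq3$, let $p$ be an integer vector nearest to $q\omega$, and let $B$ be the barrier of $p,q$. Then
\begin{equation}\label{meanB}
\int B\,d\nu\leq CN\,\|q\omega\| .
\end{equation}
\end{lem}

\begin{proof}
For any hull function $\tilde U$, the increments in \eqref{Percival} lie in $[0,2\pi]$. By monotonicity, $|\tilde U(\theta+a)-\tilde U(\theta)|$ has mean value $|a|$. Consequently
\begin{equation}\label{Lip}
|\mathcal P_\omega(\tilde U)-\mathcal P_{p/q}(\tilde U)|\leq4\pi^2d\,\|q\omega\| .
\end{equation}
The configurations $x^\theta_n:=\tilde U(\theta+2\pi n\cdot p/q)$ are periodic in the sense of section \ref{Setting}, and
\begin{equation}\label{average}
\frac1{2\pi}\int_0^{2\pi}W(x^\theta)\,d\theta=N\,\mathcal P_{p/q}(\tilde U).
\end{equation}

We recall the standard fact that $N\mathcal P_{p/q}(U_*)=\min W$ for some hull function $U_*$ \cite{ALD,KLR}. The sitewise minimum and maximum of two minimizers of $W$ are minimizers again. By the strong maximum principle, minimizers are therefore totally ordered. The translates $(x_{n+l}+2\pi j)_n$ of a minimizer $x$ are thus ordered like their mean values, i.e., like $l\cdot p/q+j$. Define $U_*(2\pi(l\cdot p/q+j)):=x_l+2\pi j$, and extend $U_*$ to a right continuous step function. All its configurations $x^\theta$ are translates of $x$, and \eqref{average} proves the fact.

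Now \eqref{Lip} and the minimality of $U$ give
\[
\mathcal P_{p/q}(U)\leq\mathcal P_\omega(U)+C\|q\omega\|\leq\mathcal P_\omega(U_*)+C\|q\omega\|\leq N^{-1}\min W+C\|q\omega\| .
\]
For $\tilde U=U$ we have $B(U(\theta))\leq W(x^\theta)-\min W$. Averaging over $\theta$ proves \eqref{meanB}.
\end{proof}

\noindent\textbf{Proof of theorem \ref{thmCremer}.}
By \eqref{Cremer} there are $q_j\to\infty$ such that, with $N_j:=q_j^d$,
\begin{equation}\label{betaj}
\|q_j\omega\|\leq\beta_j^2,\qquad\beta_j:=\exp\big(-\exp(jN_j^2)\big).
\end{equation}
Let $B_j$ be the corresponding barriers of lemma \ref{mean}.

To prove (i), let $S_j$ denote the set $S(\sqrt{2\Lambda\beta_j})$ of the $j$-th periodic problem. By \eqref{BS}, \eqref{meanB}, and Chebyshev's inequality,
\[
\nu(S_j)\geq1-CN_j\beta_j\longrightarrow1 .
\]
Hence $S_\infty:=\limsup S_j$ has full measure. For large $j$, theorem \ref{thmmain} covers $S_j$ by at most $\exp(CN_j^2)$ arcs, each of length at most $2\exp((C-j/2)N_j^2)$. For every $a>0$, the $a$-th powers of all these lengths, for all large $j$, have a finite sum. Therefore $S_\infty$ has $a$-dimensional Hausdorff measure zero, for every $a>0$.

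To prove (ii), suppose $U$ is H\"older continuous with exponent $a>0$. Then $\nu(I)\geq c_1|I|^{1/a}$ for all arcs $I$, with some $c_1>0$. Since the $B_j$ are uniformly Lipschitz, $B_j\geq\frac12\max B_j$ holds on an arc of length at least $C^{-1}\max B_j$. With some $c_2>0$ independent of $j$, lemma \ref{mean} then gives
\[
c_2\,(\max B_j)^{1+1/a}\leq\int B_j\,d\nu\leq CN_j\beta_j^2 .
\]
For large $j$, this contradicts \eqref{Blower} and \eqref{betaj}. \qed

\section{The standard map: invariant circles}\label{Circles}

Let $d=1$. Two lemmas reduce theorem \ref{thmcircle} to theorem \ref{thmCremer}. The first is the classical calibration argument \cite{MF}.

\begin{lem}\label{calibration}
Every linearization of an invariant circle is a ground state.
\end{lem}

\begin{proof}
Write the circle as a graph $r=F'(x)$, where $F(x+2\pi)-F(x)$ is constant. Put
\[
L(x,x'):=\tfrac12(x'-x)^2+V(x)+F(x)-F(x') .
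\]
Invariance under \eqref{T} gives $\partial_xL=g(x)-x'$ and $\partial_{x'}L=g^{-1}(x')-x$. Hence $L$ equals a constant $L_0$ on the Lipschitz curve $x'=g(x)$. Since $g$ is increasing, $L\geq L_0$ everywhere. Averaging $L(U(\theta),U(\theta+2\pi\omega))$ over $\theta$ shows
\[
\mathcal P_\omega(U)\geq L_0+\omega\,(F(2\pi)-F(0))
\]
for every hull function $U$. Equality holds under \eqref{lin}.
\end{proof}

Analytic circle diffeomorphisms of Liouville rotation number need not be analytically linearizable, in general. Here they are, because $T$ is entire. The argument follows an idea of Ushiki \cite{Ush}.

\begin{lem}\label{analytic}
Every real analytic invariant circle $\Gamma$ of $T$ possesses a real analytic linearization.
\end{lem}

\begin{proof}
Formula \eqref{T} defines a biholomorphic map of $(\C/2\pi\Z)\times\C$. Consider the space of germs of smooth complex curves in this manifold, with the topology of analytic continuation. It is Hausdorff by the identity theorem, and its connected components are Riemann surfaces. The complexified germs of $\Gamma$ form an embedded analytic copy of $\Gamma$ in one component $Y$. Since $T(\Gamma)=\Gamma$, the map $T$ acts as an automorphism of $Y$.

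The surface $Y$ carries the non-constant holomorphic function $e^{\mi x}$, and is therefore not compact. By uniformization, $Y$ is hyperbolic, or $\C\setminus\{0\}$, or $\C$. In the first case $T$ preserves the Poincar\'e metric. In the second case it preserves $|d\zeta/\zeta|$. In the third case $T$ is affine and preserves a compact curve; hence it preserves $|d\zeta|$. In all cases, $T$ preserves a real analytic metric on $\Gamma$, and the orientation. Normalized arclength therefore conjugates $T|_\Gamma$ to a rotation. The $x$-component of the arclength parametrization is the required linearization.
\end{proof}

\noindent\textbf{Proof of theorem \ref{thmcircle}.}
Let $U$ linearize an invariant circle of Cremer frequency. By lemma \ref{calibration} and theorem \ref{thmCremer}(ii), $U$ is not H\"older continuous. If $U^{-1}$ were H\"older continuous with exponent $a$, then $\nu(I)$ would be bounded by a constant times $|I|^a$, for all arcs $I$. Sets of Hausdorff dimension zero would be $\nu$-null, contrary to theorem \ref{thmCremer}(i). This proves (i). Claim (ii) follows from (i) and lemma \ref{analytic}. \qed

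\section{Discussion}\label{Dis}

\subsection{Earlier work}\label{Earlier}

In one complex variable, Cremer's condition \cite{Cre} has since been replaced by the optimal one. Yoccoz showed that the Brjuno condition is necessary for quadratic polynomials \cite{Yoc}. For all polynomials and for rational maps, see the recent preprints \cite{DLZ,Gey}. These results rest on the finiteness of the set of critical points, which has no evident counterpart for a diffeomorphism like \eqref{T}.

For analytic twist maps near integrability, the Brjuno condition is sufficient \cite{Gen}. MacKay conjectured that it is optimal \cite{Mac}. Herman, Mather, and Forni destroy circles of prescribed frequency by small perturbations, in finitely smooth, smooth, and analytic topologies \cite{Her,Mat88,For}; see also \cite{LW}, and \cite{MR} for finite range recurrence relations. Bounemoura destroys analytic linearizability at every non-Brjuno frequency \cite{Bou}. In all these results the map is chosen after the frequency. In theorem \ref{thmcircle} the potential is arbitrary within its class.

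For the standard map itself, Davie \cite{Dav} and Berretti and Gentile \cite{BG} relate the radius of convergence of the Lindstedt series in $k$ to the Brjuno function. The radius vanishes at non-Brjuno frequencies. This excludes a family of circles which is analytic at $k=0$. It does not exclude a circle at any given $k\neq0$.

At rational frequencies, qualitative results are available. Ushiki excluded saddle connections for entire diffeomorphisms of the plane \cite{Ush}; for twist maps see \cite{VT}. Arnaud, Massetti, and Sorrentino study the fragility of tori of periodic points in analytic families \cite{AMS}. Corollary \ref{corB} adds an explicit rate, at every parameter and in every lattice dimension. It is this rate which gives access to specified irrational frequencies.

\subsection{Origin of the tools}

The logarithmic cutoff in step 1 is the classical length--area method \cite{Ahl}. The solution count is Khovanskii's \cite{Kho}. Lemmas \ref{mean} and \ref{calibration} use standard Aubry--Mather theory. Lemma \ref{analytic} is a variant of Ushiki's argument, and may well be known to experts. The ingredient which we believe to be new is the flux comparison of steps 3 and 4, on the positive part $\Omega$ of the curve of clamped equilibria.

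Real analyticity of the potential alone would not suffice. The integrable maps of Suris \cite{Sur} have real analytic potentials with complex singularities. They possess analytic invariant circles for whole intervals of frequencies.

\subsection{What remains open}

Our results fall short of the expected truth in two respects.

First, condition \eqref{Cremer} is far from the negation of the Brjuno condition. For $d=1$, perturbation theory suggests barriers of size $\exp(-Cq)$, whereas we only prove $\exp(-\exp(Cq^2))$. The main loss occurs in lemma \ref{count}, which counts all complex solutions in a large box.

Second, we do not exclude Lipschitz invariant circles of Cremer frequency which are not analytic. Theorem \ref{thmCremer} constrains their dynamics severely, but it does not produce a jump of the hull function. For that, one would want an explicit lower bound for the heteroclinic barriers at $p/q$, in addition to the periodic barriers of corollary \ref{corB}. The heteroclinic problem involves infinitely many sites, and our solution count does not apply to it.

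\end{document}
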